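# The double exponential theorem is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented group with linear isodiametric function, exponential filling length function and doubly exponential Dehn function. This answers a question of Stallings and shows that the 1991 bound of Cohen and Gersten is optimal. The same construction gives a polynomially bounded Dehn function that is not equivalent to any superadditive function, disproving a conjecture of Guba and Sapir.

## 1. Introduction

Let $\langle X\mid R\rangle$ be a finite presentation. A word is *null* if it represents the identity. Its *area* is the least number of factors needed to write it, in the free group $F(X)$, as a product of words $vr^{\pm1}v^{-1}$ with $r\in R$. Define the subgroups
$$N_m=\langle\, vrv^{-1} : r\in R,\ |v|\le m\,\rangle\le F(X).$$
We consider three filling functions.

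- The *Dehn function* $\delta(n)$ is the largest area of a null word of length at most $n$.
- The *isodiametric function* $\operatorname{Diam}(n)$ is the least $m$ such that $N_m$ contains all these words. Up to an additive error $n+O(1)$, it is the intrinsic diameter function of van Kampen diagrams [DR, §2.4].
- The *filling length function* $\operatorname{FL}(n)$ is the least $L$ such that all these words can be reduced to the empty word through words of length at most $L$, using relators, free cancellations and free insertions.

Write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\simeq g$ if also $g\preceq f$. Up to $\simeq$, the three functions depend only on the group.

### Previous results

For every finite presentation there is $C>1$ such that
$$\delta(n)\preceq C^{\operatorname{FL}(n)},\qquad \operatorname{FL}(n)\preceq C^{\operatorname{Diam}(n)+n},\qquad \delta(n)\preceq C^{C^{\operatorname{Diam}(n)+n}}.\tag{1}$$
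The first inequality is due to Gersten and Gromov [Gr, 5.C]. For the second, see [GR, Theorem 1] and the examples preceding it. The third is the *double exponential theorem* of Cohen [Co] and Gersten [Ge1].

Stallings asked whether a single exponential always suffices in the third inequality; see the open question at the end of [GR]. Gromov observed that it would suffice if $\operatorname{FL}\preceq\operatorname{Diam}$ always held. Gersten and Riley [GR] proved a single exponential bound for diagrams of bounded valence, and recorded that they knew no group violating $\operatorname{FL}\preceq\operatorname{Diam}$. Frankel and Katz [FK] showed that the Riemannian analogue of this last inequality fails, but their examples do not come from groups.

To my knowledge, the largest previously known gap between diameter and area in a group was a single exponential, as in $BS(1,2)$. The double exponential is still the general bound quoted in [DR].

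### New results

**Theorem A.** *There is an explicit finitely presented group with*
$$\operatorname{Diam}(n)\simeq n,\qquad \operatorname{FL}(n)\simeq 2^n,\qquad \delta(n)\simeq 2^{2^n}.$$

Thus Stallings' question has a negative answer, $\operatorname{FL}\preceq\operatorname{Diam}$ fails for groups, and a single group attains all three bounds in (1).

The construction has a second application. A function $f$ is *superadditive* if $f(m+n)\ge f(m)+f(n)$. Following work of Brick [Bk], Guba and Sapir [GS] proved that the Dehn function of a nontrivial free product is equivalent to a superadditive function. They conjectured the same for all finitely presented groups. The conjecture is still used as an unproved hypothesis in [GW].

**Theorem B.** *For every integer $\kappa\ge2$ there is a finite presentation of a group $G$ whose Dehn function is polynomially bounded and satisfies*
$$\delta(n)\ge n^\kappa\quad\text{and}\quad\delta(n^\kappa)\le2\delta(n)\qquad\text{for infinitely many }n.$$
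*This function is not equivalent to any superadditive function. In particular, $G$ and $G*\mathbb Z$ have inequivalent Dehn functions.*

### Method and credit

Our construction resembles that of Gillis and Wagner [GW], who separate conjugator length from area. They run a computation in parallel copies, close it with a hub relator, and treat the entire computation as one *disk* of an infinite presentation. Lengths are estimated over this disk presentation, where the cost of the computation is invisible. Area still pays that cost. Disk presentations go back to Sapir, Birget and Rips [SBR] and to Ol'shanskii.

We likewise separate diameter from area, and use the terminology of [GW], but our parallel copies commute. This lets us impose linear recurrences among disk words. A Fibonacci recurrence of length $2^n$ among words of length $O(n)$ produces doubly exponential area. The whole recurrence takes place inside $N_{O(n)}$, because $N_{O(n)}$ is a subgroup.

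In place of an $S$-machine we use Higman's rope trick [Hi], applied to a standard fibre product. The lower bounds adapt the central extension method (see [BMS]). No technical result of [GW] is needed.

## 2. The construction

We write $[u,v]=u^{-1}v^{-1}uv$. Implicit constants depend only on the data of the construction.

Let $\Gamma=\langle A\mid R_\Gamma\rangle$ be a finitely presented group. Fix a geodesic word $\bar g$ for each $g\in\Gamma$. Put $Y=A\sqcup\{q,y\}$ and
$$K=\langle Y\mid R_\Gamma\rangle=\Gamma*\langle q\rangle*\langle y\rangle,\qquad e(g)=[\bar g^{-1}q\bar g,\ y],\qquad D=K/\langle\!\langle e(g):g\in\Gamma\rangle\!\rangle .$$
The word $e(g)$ has length $4|g|+4$.

Call $\alpha:\Gamma\to\Gamma$ *affine* if $\alpha(g)=\gamma\varphi(g)$ for some $\gamma\in\Gamma$ and some endomorphism $\varphi$. It determines a substitution $\alpha_*$ on words over $Y$:
$$a\mapsto\overline{\varphi(a)}\quad(a\in A),\qquad q\mapsto\bar\gamma^{-1}q\bar\gamma,\qquad y\mapsto y.$$
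Then
$$\alpha_*(e(g))=[u^{-1}qu,\ y],\quad\text{where }u=\bar\gamma\,\alpha_*(\bar g)\text{ represents }\alpha(g).\tag{2}$$
So $\alpha_*$ induces endomorphisms of $K$ and of $D$.

Take five disjoint alphabets, called *blocks*:
$$A'\sqcup\{q'\},\qquad A''\sqcup\{y''\},\qquad Y_1,\qquad Y_2,\qquad Y_3.$$
Here $A',A''$ are copies of $A$, and each $Y_i$ is a copy of $Y$. For a word $w$ over $Y$, let $w_i$ be its copy over $Y_i$. The copies $e_i(g)$ of $e(g)$ are the *disk words*.

The first two blocks generate
$$B=(\Gamma*\langle q'\rangle)\times(\Gamma*\langle y''\rangle),$$
and all five generate $H=B\times D^3$. The substitution
$$\iota(a)=a'a''\quad(a\in A),\qquad\iota(q)=q',\qquad\iota(y)=y''$$
induces a homomorphism $\iota:D\to B$.

A *rule* $\rho$ is a family $(\alpha_i)_{i\in I}$ of affine maps, where $I=I_\rho\subseteq\{1,2,3\}$. Define
$$W_\rho(g)=\prod_{i\in I}e_i(\alpha_i(g))\quad(g\in\Gamma),\qquad \psi_\rho(x)=\prod_{i\in I}(\alpha_{i*}(x))_i\quad(x\in Y).$$
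We usually specify a rule by writing down $W_\rho(g)$.

Fix a finite set of rules and a finite set $\Sigma\subset\Gamma$. The group $G=\langle X\mid R\rangle$ is generated by the five blocks and one *stable letter* $s_\rho$ for each rule. It has the following finitely many relations.

- **(R1)** The relators $R_\Gamma$ in each of the five copies of $A$, and the commutators of any two letters from different blocks.
- **(R2)** $s_\rho^{-1}\iota(x)s_\rho=\iota(x)\psi_\rho(x)$ for every rule $\rho$ and $x\in Y$.
- **(R3)** $s_\rho^{-1}xs_\rho=x$ for every rule $\rho$ and $x\in Y_i$ with $i\notin I_\rho$.
- **(R4)** The *hubs* $e_1(\sigma)=1$ for $\sigma\in\Sigma$.

A *$\Gamma$-word* is a word in one copy of $A$ that is trivial in $\Gamma$. Let $R^+$ consist of $R$, all $\Gamma$-words and all disk words. The *disk presentation* $\langle X\mid R^+\rangle$ defines a quotient $\bar G$ of $G$. Killing the stable letters and the $Y_i$ retracts both $G$ and $\bar G$ onto $B$.

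## 3. Fillings over the disk presentation

A *move of size at most $m$* replaces a word $w$ by a word freely equal to $vr^{\pm1}v^{-1}w$, where $r\in R^+$ and $|v|,|r|\le m$. Free cancellations and insertions are not counted. We repeatedly use the following observation.

> If $k$ moves of size at most $m$ turn $w$ into $w'$, then $k$ moves of size at most $m+|u|$ turn $uwv$ into $uw'v$. The length of $v$ is irrelevant.

**Lemma 1.**

(a) *Let $w$ be a word over $Y$ of length at most $n$ with $\iota(w)=1$ in $B$. Then $w$ lies in the normal closure in $K$ of $\{e(g):|g|\le n\}$. Each copy $w_i$ can be reduced to the empty word by $O(n^2)$ moves of size $O(n)$.*

(b) *The map $\iota:D\to B$ is injective, and $|d|\le2|\iota(d)|$ for all $d\in D$.*

(c) *If two words of length at most $n$ without stable letters are equal in $H$, then $O(n^2)$ moves of size $O(n)$ turn one into the other.*

*Proof.* (a) We work in one copy $Y_i$ and omit the index. For a prefix $v$ of $w$, let $Q$ be obtained from $v$ by deleting the letters $y^{\pm1}$, let $P$ be obtained by deleting $q^{\pm1}$, and let $U$ be obtained by deleting both. Put $\hat v=QU^{-1}P$.

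Let $x$ be the next letter of $w$. We turn $\hat vx$ into $\widehat{vx}$. If $x\ne q^{\pm1}$, these words are freely equal. If $x=q^{\pm1}$, we must move $x$ to the left of $U^{-1}P$. Write
$$P=u_0y^{\epsilon_1}u_1\cdots y^{\epsilon_k}u_k,\qquad v_j=u_j\cdots u_k,\qquad z_j=v_j^{-1}y^{\epsilon_j}v_j,$$
where the $u_j$ are words over $A$ and $\epsilon_j=\pm1$. Then $U^{-1}P$ is freely equal to $z_1\cdots z_k$. Each partial product $z_1\cdots z_j$ has reduced length at most $2n$.

Interchanging $z_j$ and $x$ uses the disk word $e(g)$, where $g$ is represented by $v_j^{-1}$. It also uses at most four $\Gamma$-words, to pass between $v_j^{-1}$ and $\bar g$. Here $|g|\le n$, and all these moves have size $O(n)$. Processing the letters of $w$ in order therefore turns $w$ into $\hat w$ in $O(n^2)$ moves of size $O(n)$.

For $v=w$, the hypothesis gives $Q=1$ in $\Gamma*\langle q\rangle$ and $P=1$ in $\Gamma*\langle y\rangle$. Hence also $U=1$ in $\Gamma$. By the normal form theorem for free products, each of these words is erased by free cancellations and at most $n$ deletions of subwords that are $\Gamma$-words. This proves both assertions.

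(b) Injectivity follows from (a). Let $Q$ and $P$ be geodesic words for the two coordinates of $\iota(d)$, written without primes. They have the same image in $\Gamma$. If $U$ is $Q$ with $q^{\pm1}$ deleted, then $\iota(QU^{-1}P)=\iota(d)$. So $|d|\le2|Q|+|P|$.

(c) It suffices to erase a word of length at most $2n$ that is trivial in $H$. Sort its letters by block, using $O(n^2)$ commutators from (R1). Each of the five resulting words is trivial in its own factor. Erase the first two by the free product argument above and the other three by (a). ∎

For each rule $\rho$, Lemma 1(b) gives two injective homomorphisms from $D\times\prod_{i\notin I_\rho}D$ to $H$:
$$(d,c)\mapsto\iota(d)c,\qquad (d,c)\mapsto\iota(d)\psi_\rho(d)c.$$
Call their images $L_\rho$ and $L'_\rho$. Comparing presentations shows that $\bar G$ is the multiple HNN extension of $H$ in which $s_\rho$ conjugates the first embedding to the second.

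**Proposition 2.** *A word $w$ of length at most $n$ that is trivial in $\bar G$ can be reduced to the empty word by $O(n^3)$ moves of size $O(n)$.*

*Proof.* Call a word *closed* if it represents an element of $H\le\bar G$. Every closed word $v$ has one of these forms:

1. $v$ is empty or is a single non-stable letter;
2. $v=v_1v_2$ with $v_1,v_2$ nonempty and closed;
3. $v=s_\rho^{-1}v's_\rho$ with $v'$ representing an element of $L_\rho$, or $v=s_\rho v's_\rho^{-1}$ with $v'$ representing an element of $L'_\rho$.

Indeed, outside cases 1 and 2, the path of $v$ in the Bass–Serre tree leaves the base vertex at the first letter and first returns at the last letter. It must return along the same edge.

Let $(\beta,d_1,d_2,d_3)\in H$ be the value of $v$. The retraction to $B$ gives $|\beta|\le|v|$. We claim that $|d_i|\le C|v|$, where $C\geq 1$ is at least twice the length of every word $\alpha_{i*}(x)$ occurring in (R2).

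Argue by induction on $|v|$. Cases 1 and 2 are immediate. In case 3 we have $\beta=\iota(d)$, and $|d|\le2|v|$ by Lemma 1(b). For $i\notin I_\rho$, the coordinate $d_i$ is the same for $v$ and $v'$. For $i\in I_\rho$, it is $1$ or $\alpha_{i*}(d)$. The claim follows.

Consequently, for each closed subword $v$ of $w$, a geodesic word $\nu(v)$ for its value in $H$ has length $O(n)$.

Now let $uv$ be a prefix of $w$ with $v$ closed. We turn $uv$ into $u\nu(v)$ recursively. Case 1 is covered by Lemma 1(c). In case 2 we use
$$uv_1v_2\ \to\ uv_1\nu(v_2)\ \to\ u\nu(v_1)\nu(v_2)\ \to\ u\nu(v).$$
The first two steps are recursive, and the last is Lemma 1(c).

In case 3, suppose $v=s_\rho^{-1}v's_\rho$. First replace $v'$ by $\nu(v')$ recursively. By the length estimates, $\nu(v')$ is equal in $H$ to a product $z$ of $O(n)$ factors, each a word $\iota(x)^{\pm1}$ or a letter of some $Y_i^{\pm1}$ with $i\notin I_\rho$. Let $z'$ be obtained from $z$ by replacing each factor $\iota(x)^{\pm1}$ by $(\iota(x)\psi_\rho(x))^{\pm1}$. Then use
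$$us_\rho^{-1}\nu(v')s_\rho\ \to\ us_\rho^{-1}zs_\rho\ \to\ uz'\ \to\ u\nu(v).$$
The middle step takes $O(n)$ applications of (R2) and (R3). The other two are Lemma 1(c). For $v=s_\rho v's_\rho^{-1}$, exchange the roles of $z$ and $z'$.

Starting from $v=w$, there are $O(n)$ recursive calls. In every call, $u$ is a prefix of the original word, so $|u|\le n$. Each call therefore contributes $O(n^2)$ moves of size $O(n)$. Finally, $\nu(w)$ is empty. ∎

The words $W_\rho(g)$ can be erased without using disk words.

**Lemma 3.** *If $|g|\le n$, then $W_\rho(g)$ can be reduced to the empty word by moves of size $O(n)$ that use $O(n^2)$ relators from $R$, at most twelve $\Gamma$-words, and nothing else.*

*Proof.* By (2), at most twelve $\Gamma$-words turn $W_\rho(g)$ into $V=\prod_{i\in I_\rho}(\alpha_{i*}(e(g)))_i$.

The word $z=\iota(e(g))$ becomes freely trivial when its letters are sorted by block. So it can be inserted or erased using $O(n^2)$ commutators. Define $z'$ from $z$ as in the preceding proof. Sorting $z'$ and sorting $zV$ give the same word. Thus (R1) and (R2) give
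$$V\ \to\ zV\ \to\ z'\ \to\ s_\rho^{-1}zs_\rho\ \to\ 1,$$
using $O(n^2)$ relators and passing only through words of length $O(n)$. ∎

## 4. A lower bound for area

Let $Z$ be an abelian group, written additively. Functions $f_1,f_2,f_3:\Gamma\to Z$ are *$T$-consistent* if
$$\sum_{i\in I}f_i(\alpha_i(g))=0$$
for every rule $(\alpha_i)_{i\in I}$ and every $g$ with $|g|\le T$.

**Proposition 4.** *Suppose that $w=e_1(g_1)\cdots e_1(g_k)$ is null in $G$ with area at most $T$, and that $f_1,f_2,f_3$ are $T$-consistent. Then $f_1(g_1)+\dots+f_1(g_k)$ is a sum of at most $T$ elements $\pm f_1(\sigma)$ with $\sigma\in\Sigma$.*

*Proof.* The elements $g^{-1}qg$, for $g\in\Gamma$, freely generate a subgroup $S$ of $\Gamma*\langle q\rangle$. The group $S\times Z$ has an automorphism that fixes $Z$ pointwise and sends $(g^{-1}qg,0)$ to $(g^{-1}qg,f_i(g))$. Let $E_i$ be the HNN extension of $(\Gamma*\langle q\rangle)\times Z$ in which a letter $y$ induces this automorphism. Then $Z$ embeds centrally in $E_i$, and the word $e(g)$ represents $f_i(g)$.

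Let $E$ be the central product of $E_1,E_2,E_3$, identifying their copies of $Z$. Define $\lambda:F(X)\to E$ by sending the letters of $Y_i$ to the corresponding elements of $E_i$, and all other letters to $1$. This map kills (R1) and sends $e_i(g)$ to $f_i(g)$. By (2) and consistency, the homomorphism $\lambda\psi_\rho:K\to E$ kills every $e(g)$ with $|g|\le T$.

Take a van Kampen diagram for $w$ over $R$ with at most $T$ faces. Give each non-stable edge the $\lambda$-value of its label. We shall assign values in $E$ to the stable edges too.

No stable edge lies on the boundary. So the faces of types (R2) and (R3) form closed corridors, each belonging to one rule $\rho$. Read the two sides of such a corridor from the ends of one of its stable edges. We obtain words
$$z=z_1\cdots z_m,\qquad z'=z'_1\cdots z'_m,\qquad m\le T.$$
For each $j$, either $z_j=z'_j$ is a letter of some $Y_i^{\pm1}$ with $i\notin I_\rho$, or
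$$z_j=\iota(x)^{\pm1},\qquad z'_j=(\iota(x)\psi_\rho(x))^{\pm1}.$$
Let $u$ be the word over $Y$ formed by the letters $x^{\pm1}$ from the factors of the second kind.

Since $z$ labels a closed path, it is trivial in $G$. Retracting to $B$ gives $\iota(u)=1$. As $|u|\le T$, Lemma 1(a) gives $\lambda\psi_\rho(u)=1$. The images of different blocks commute, so
$$\lambda(z')=\lambda\psi_\rho(u)\,\lambda(z)=\lambda(z).$$

Give the successive stable edges of the corridor the values
$$\tau_0=1,\qquad \tau_j=\lambda(z_j)^{-1}\tau_{j-1}\lambda(z'_j).$$
This is well defined around the corridor, because $\tau_m=\lambda(z)^{-1}\lambda(z')=\tau_0$. The product of the values around each face of the corridor is now $1$.

Do this for every corridor. Every face then has boundary product $1$, except that a hub has the central boundary product $\pm f_1(\sigma)$. The boundary product $\lambda(w)$ of the diagram is a product of conjugates of the boundary products of its faces, one for each face. The conclusion follows. ∎

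## 5. Proof of Theorem A

Take
$$\Gamma=\langle a,b,t\mid [a,b]=1,\ tat^{-1}=a^2b,\ tbt^{-1}=ab\rangle=\mathbb Z^2\rtimes_M\mathbb Z,\qquad M=\begin{pmatrix}2&1\\1&1\end{pmatrix}.$$
Every element is uniquely of the form $a^ib^jt^k$. Put
$$\Omega_n=\{a^ib^jt^k:\ |i|,|j|\le3^n,\ |k|\le n\}.$$
The following facts are well known (compare [Br, Ge2]). We include proofs.

**Lemma 5.** *The set $\Omega_n$ contains the ball of radius $n$, and all its elements have length $O(n)$. Moreover, $\operatorname{Diam}_\Gamma(n)=O(n)$.*

*Proof.* Left multiplication by $a^{\pm1}$ or $b^{\pm1}$ adds at most $1$ to $|i|+|j|$. Left multiplication by $t^{\pm1}$ at most triples it. This gives the first assertion.

Let $l_k=\operatorname{tr}M^k$. Then $M^k+M^{-k}=l_k\,\mathrm{Id}$. The sequence $l_k$ increases exponentially, with $l_0=2$ and $l_{k+1}\le3l_k$. So every integer $0\le i\le3^n$ has a greedy expansion
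$$i=\epsilon+\sum_{k=0}^{m}c_kl_k,\qquad \epsilon\in\{0,1\},\quad c_k\in\{0,1,2\},\quad m=O(n).$$
For $x\in\{a,b\}$ this gives
$$x^i=x^\epsilon\prod_{k=0}^m t^kx^{c_k}t^{-k}\ \prod_{k=0}^m t^{-k}x^{c_k}t^{k}.$$
After free reduction, the right side has length $O(n)$. This proves the second assertion.

For the last, write $g=t^kv$ with $v\in\mathbb Z^2$. For $0\le\tau\le1$, put $g(\tau)=t^k\lfloor\tau v\rfloor$, rounding each coordinate. There is a constant $c$ such that $g(\tau)$ and $h(\tau)$ are at distance at most $c$ whenever $g$ and $h$ are adjacent. This is clear for $h=ga$ and $h=gb$. For $h=gt$, it holds because $\lfloor\tau M^{-1}v\rfloor-M^{-1}\lfloor\tau v\rfloor$ is bounded.

Let $1=g_0,g_1,\dots,g_n=1$ be the vertices of a loop. Joining the successive points $g_p(\tau)$ by geodesics gives a loop of length at most $cn$ based at $1$. Decrease $\tau$ from $1$ to $0$ in steps so small that each $g_p(\tau)$ moves by at most $2$. Consecutive loops differ by $n$ null words of length at most $2c+4$, conjugated by words of length at most $cn$. The final loop lies in $\langle t\rangle$ and is freely trivial. There are only finitely many null words of length at most $2c+4$, so $\operatorname{Diam}_\Gamma(n)\le cn+O(1)$. ∎

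Let $G$ be the group of Section 2 with $\Sigma=\{1,a\}$ and the five rules
$$\begin{aligned}
W_1(g)&=e_1(g)\,e_2(g), & W_2(g)&=e_1(g)\,e_3(g),\\
W_3(g)&=e_1(gt)\,e_2(g), & W_4(g)&=e_1(bg)\,e_2(g),\\
W_5(g)&=e_1(a^2g)\,e_2(ag)\,e_3(g).
\end{aligned}$$
All the maps occurring here are affine, since $gt=t\,(t^{-1}gt)$. The presentation has 28 generators.

**The diameter is linear.** By Lemma 5 and (R1), a $\Gamma$-word of length $O(n)$ lies in $N_{O(n)}$. By Lemmas 3 and 5, there is therefore $m=O(n)$ such that $N_m$ contains $W_1(g),\dots,W_5(g)$ for all $g\in\Omega_n$.

Call $g\in\Omega_n$ *good* if $e_1(g)\in N_m$. We now use only that $N_m$ is a subgroup of $F(X)$.

- By $W_1$ and $W_2$, each of the conditions $e_2(g)\in N_m$ and $e_3(g)\in N_m$ is equivalent to $g$ being good.
- By (R4), the elements $1$ and $a$ are good.
- By $W_5$, if two of $a^i,a^{i+1},a^{i+2}\in\Omega_n$ are good, so is the third. Hence all $a^i\in\Omega_n$ are good.
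- By $W_4$, all $a^ib^j\in\Omega_n$ are then good.
- By $W_3$, all elements of $\Omega_n$ are then good.

Thus $e_i(g)\in N_{O(n)}$ whenever $|g|\le n$. It follows that $vrv^{-1}\in N_{O(n)}$ whenever $r\in R^+$ and $|v|,|r|=O(n)$. By Proposition 2, every null word of length at most $n$ is freely equal to a product of such words and their inverses. Hence $\operatorname{Diam}(n)=O(n)$.

**The area is doubly exponential.** Let $(F_i)_{i\in\mathbb Z}$ be the Fibonacci sequence, with $F_0=0$, $F_1=1$ and $F_{i+2}=F_{i+1}+F_i$. Take $Z=\mathbb Z$ and
$$f_1(a^ib^jt^k)=F_i,\qquad f_2=f_3=-f_1.$$
We have $f_1(gt)=f_1(bg)=f_1(g)$ and $f_1(a^2g)=f_1(ag)+f_1(g)$. So these functions are $T$-consistent for every $T$. The two hubs have values $0$ and $1$.

We showed above that $e_1(a^{2^n})$ is null. It has length $O(n)$ by Lemma 5. Proposition 4 gives
$$\operatorname{Area}\bigl(e_1(a^{2^n})\bigr)\ \ge\ F_{2^n}\ \ge\ 2^{2^{n-1}-1}.$$
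Therefore $\delta(n)\succeq2^{2^n}$.

The third inequality in (1) now gives $\delta(n)\simeq2^{2^n}$, and the first two give $\operatorname{FL}(n)\simeq2^n$. This proves Theorem A. ∎

## 6. Proof of Theorem B

We now make the disk words central and of order at most two, by derivations of small area. Two copies of an expensive null disk word can then be cancelled cheaply, so each such word is paid for at most once. We also arrange that the expensive words occur only at widely separated scales.

Fix $\kappa\ge2$, and put
$$p=8\kappa+1,\qquad d=\kappa+2,\qquad n_j=2^{d^j}\quad(j\ge0).$$

### 6.1. A graph

Let $\Gamma=\mathbb Z^4$ with its standard presentation. Define a graph $\mathcal G$ on $\Gamma\sqcup\{o\}$ with the following edges, for all integers $m,x,z,k$:
$$\begin{array}{lrcl}
\text{(E1)}&(0,2m,x,0)&\sim&(0,m,2^{p-1}x,0),\\
\text{(E2)}&(0,1,z,0)&\sim&(1,z,z,0),\\
\text{(E3)}&(1,z,2^px,k)&\sim&(1,z,x,k+1),\\
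\text{(E4)}&(1,z,1,k)&\sim&(2,z,k,0),\\
\text{(E5)}&(2,z,dk,0)&\sim&(2,z,k,0),\\
\text{(E6)}&(2,z,1,0)&\sim&o.
\end{array}$$
The *type* of a vertex of $\Gamma$ is its first coordinate. Its *size* is its sup norm, and $o$ has size $0$.

Put $h_j=(0,n_j,n_j,0)$. This vertex is joined to $o$ by a path passing through
$$(0,1,n_j^p,0),\quad(1,n_j^p,n_j^p,0),\quad(1,n_j^p,1,d^j),\quad(2,n_j^p,d^j,0),\quad(2,n_j^p,1,0).\tag{3}$$
The path has $O(\log n_j)$ edges, and its vertices have size at most $n_j^p$.

Given $n\ge2$, call a path *short* if it has $O(n)$ edges and all its vertices have size at most $2n$.

**Lemma 6.** *Two vertices of size at most $n$ in the same component of $\mathcal G$, other than the component of $o$, are joined by a short path. A vertex of size at most $n$ in the component of $o$ is joined by a short path to $o$ or to some $h_j$ with $n_j\le n$.*

*Proof.* Vertices of $\Gamma$ whose type is not $0$, $1$ or $2$ are isolated. A *line* is a component of the subgraph spanned by the vertices of one of these three types. Ignoring loops, each line is a finite or infinite path. Along it every coordinate is monotone, and some coordinate is strictly monotone. So two vertices of size at most $2n$ on one line are joined by a short path.

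A type 0 line contains at most one vertex $(0,1,z,0)$, so at most one edge leaves it. Deleting these lines does not affect which of the other vertices are connected.

Consider the graph that remains. The line through $(1,z,x,k)$ meets an edge (E4) exactly when $x=2^{pl}$ for some $l\ge0$. That edge is then unique and leads to $(2,z,k+l,0)$. If the starting vertex has size at most $n$, the path to this type 2 vertex is short.

Hence each component of the remaining graph is one of the following:

- a single type 1 line;
- a type 2 line with type 1 lines attached;
- the vertex $o$, together with the lines through the vertices $(2,z,1,0)$ and the type 1 lines attached to them.

Both assertions follow for vertices of types 1 and 2. Note also that the coordinate $z$ is constant on components of the first two kinds.

Now let $\xi=(0,m,x,0)$ have size at most $n$. If no edge leaves its line, we are done. Otherwise, since $m^{p-1}x$ is constant along the line, the line is attached to $(1,z,z,0)$ with $z=m^{p-1}x$. By the description above, this vertex is connected to $o$ exactly when $z=n_j^p$ for some $j$.

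If $z=n_j^p$, then $h_j$ lies on the line of $\xi$. Moreover $n_j^p=m^{p-1}x\le n^p$, so $n_j\le n$, as required.

Otherwise, all vertices of types 1 and 2 in the component of $\xi$ have second coordinate $z$. So the component contains only one type 0 line. Let $\eta$ be a vertex of size at most $n$ in this component. If $\eta$ is on the line of $\xi$, we are done. If not, then $|z|\le n$. A short path then joins $\xi$ to $(1,z,z,0)$, and the case already treated joins that vertex to $\eta$. ∎

### 6.2. The group

Regard $(m,x,z,k)$ as a variable $g\in\Gamma$. Each of (E1)–(E5) has the form $\alpha(g)\sim\alpha'(g)$ with $\alpha,\alpha'$ affine, and (E6) has the form $\alpha(g)\sim o$. An edge whose ends have size at most $n$ arises from some $g$ of size at most $n$.

Let $G$ be the group of Section 2 with $\Sigma=\varnothing$ and these nine rules:

- $e_1(g)e_2(g)$, $\ e_1(g)e_3(g)$ and $e_2(g)e_3(g)$;
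- $e_1(\alpha(g))\,e_2(\alpha'(g))$ for each of (E1)–(E5);
- $e_1(\alpha(g))$ for (E6).

The *cost* of replacing a subword $u$ by $u'$ is $\operatorname{Area}(u'u^{-1})$. Since $\mathbb Z^4$ has quadratic Dehn function, Lemma 3 gives $\operatorname{Area}(W_\rho(g))=O(n^2)$ for $|g|=O(n)$. Hence, for $g,h$ of size $O(n)$, each of the following operations costs $O(n^2)$.

1. *Replacing $e_i(g)^{\pm1}$ by $e_1(g)$, or deleting $e_1(g)^2$.* This takes boundedly many applications of the first three rules.
2. *Moving $e_1(g)$ past a generator.* Every rule has $|I_\rho|\le2$. So by (R1) and (R3), each generator commutes with all letters of some $Y_i$. Convert $e_1(g)$ to $e_i(g)$, move it, and convert it back.
3. *Interchanging $e_1(g)$ and $e_1(h)$.* Convert one of them to the second block and use (R1).
4. *Replacing $e_1(g)$ by $e_1(h)$ when $g\sim h$, or deleting $e_1(g)$ when $g\sim o$.* Use the corresponding rule and operation 1.

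By (3), the word $e_1(h_j)$ is null. Let $T_j$ be its area. We claim that
$$n_j^p\le T_j\le Cn_j^{3p}.\tag{4}$$
The upper bound follows by applying operation 4 along the path (3).

For the lower bound, take $Z=\mathbb Z/2$ and let $f_1=f_2=f_3$ be the indicator function of the line through $h_j$. The only edge leaving this line is (E2) with $z=n_j^p$. So these functions are $T$-consistent for every $T<n_j^p$. Since $f_1(h_j)\ne0$ and there are no hubs, Proposition 4 gives $T_j\ge n_j^p$.

**Lemma 7.** *There is a constant $C$ such that*
$$\delta(n)\le Cn^8+\sum_{j:\ n_j\le Cn}T_j.$$

*Proof.* Let $w$ be null in $G$ with $|w|\le n$. By Proposition 2, it is freely equal to a product of $O(n^3)$ words $vr^{\pm1}v^{-1}$ with $r\in R^+$ and $|v|,|r|=O(n)$.

Delete the factors for which $r\in R$ or $r$ is a $\Gamma$-word. This costs $O(n^5)$. Operations 1 and 2 replace each remaining factor by a word $e_1(g)$, at total cost $O(n^6)$. We obtain a null word
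$$e_1(g_1)\cdots e_1(g_k),\qquad k=O(n^3),\quad |g_l|=O(n).$$

Consider a component of $\mathcal G$ that does not contain $o$. Taking its indicator function mod $2$ for all three $f_i$ gives functions that are $T$-consistent for every $T$. By Proposition 4, the component contains an even number of the $g_l$, counted with multiplicity. Pair them up.

Now apply Lemma 6, at scale $O(n)$, together with operation 4. We make the two factors in each pair equal. Each factor from the component of $o$ is either deleted or replaced by some $e_1(h_j)$ with $n_j=O(n)$. The total cost is $O(n^6)$.

Finally, sort the factors using $O(n^6)$ interchanges, and delete squares. This costs $O(n^8)$. What remains is a product of words $e_1(h_j)$ with $n_j=O(n)$, in which each index $j$ occurs at most once. ∎

### 6.3. Conclusion

We have $n_{j+1}=n_j^d$. So (4) and Lemma 7 give $\delta(n)=O(n^{3p})$, a polynomial bound.

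Let $\ell_j=8n_j+4$, the length of $e_1(h_j)$. For large $j$,
$$\delta(\ell_j)\ge T_j\ge n_j^p\ge\ell_j^\kappa.$$
Since $d>\kappa$, we also have $n_{j+1}>C\ell_j^\kappa$ for large $j$. Lemma 7 and (4) then give
$$\delta(\ell_j^\kappa)\le T_j+O(n_j^{8\kappa})+O(n_j^{3p/d}).$$
Both error terms are $o(n_j^p)$, because $p>8\kappa$ and $d\ge4$. Hence $\delta(\ell_j^\kappa)\le2\delta(\ell_j)$ for all large $j$.

Suppose that $\delta\simeq f$ for a superadditive function $f$. Put $n=\ell_j$ and $k=\lfloor\sqrt n\rfloor$. For a constant $C$ and all large $j$,
$$\begin{aligned}
k\,\delta(n)&\le Ck\,f(Cn+C)+O(kn)\\
&\le Cf\bigl(k(Cn+C)\bigr)+O(kn)\\
&\le C^2\delta(n^2)+O(n^2)\\
&=O(\delta(n)).
\end{aligned}$$
This is impossible, since $k\to\infty$.

By [GS], the Dehn function of $G*\mathbb Z$ is equivalent to a superadditive function. It is therefore not equivalent to the Dehn function of $G$. This proves Theorem B. ∎
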